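\documentclass[10pt]{amsart}
\usepackage{amssymb,a4wide}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\tM}{\widetilde{M}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Closed manifolds admitting local Killing tensors]{Closed negatively curved manifolds\\ admitting local Killing tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Killing tensor is a first integral of the geodesic flow which is a homogeneous polynomial in the velocities. We prove that a closed Riemannian manifold of negative curvature is locally symmetric if its universal cover carries one Killing tensor, of any valence, that is not a multiple of a power of the metric. For surfaces of negative Euler characteristic no curvature assumption is needed. For real-analytic metrics it suffices that the Killing tensor exists on an arbitrarily small open set. This extends Eberlein's theorem from Killing vector fields to all Killing tensors, and the Kozlov--Kolokoltsov theorem from global to local polynomial integrals.
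\end{abstract}
\maketitle

\section{Introduction}

\subsection{Definitions, results and motivation}

Let $(M,g)$ be a smooth connected Riemannian manifold of dimension $n\geq 2$. A \emph{Killing tensor of valence $l$} is a smooth function $F:TM\to\R$ which is a homogeneous polynomial of degree $l$ on each fibre and satisfies
\[
\tfrac{d}{dt}F(\dot c(t))=0
\]
for every geodesic $c$. Valence one corresponds to Killing vector fields. The constant multiples of the powers of $Q(v)=g(v,v)$ are called \emph{trivial}. In valence at least two, the Hamiltonian flow of $F$ does not come from a flow on $M$, and one speaks of a \emph{hidden symmetry}.

We show that on a closed manifold of negative curvature a single hidden symmetry forces the metric to be locally symmetric. The symmetry need only be defined on the universal cover or, for an analytic metric, near one point. Three lines of work lead to this question.

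The first is the study of projective and c-projective vector fields. Locally there are many metrics with such fields. For surfaces their description is a problem of Sophus Lie, see \cite{BMM,MMS}. For K\"ahler surfaces it was carried out by Bolsinov, Matveev, Mettler and Rosemann \cite{BMMR}, whose paper is our starting point. On a closed manifold, by contrast, a non-affine field of this kind exists only for the model geometries. These are the projective Lichnerowicz theorem for Riemannian metrics \cite{M07} and the Yano--Obata theorem \cite{MR,BMMR,BMR,CEMN}. Both assume that the field is globally defined, so they leave open whether the local examples can occur on closed manifolds with a multivalued symmetry. Since such fields give rise to Killing tensors, it is natural to ask this for Killing tensors in general.

The second is Eberlein's theorem \cite{Eb}: \emph{if $M$ is closed and negatively curved and the isometry group of its universal cover is not discrete, then $M$ is locally symmetric.} Farb and Weinberger \cite{FW} extended this theory to aspherical manifolds. In negative curvature it already settles the c-projective case of our question, because a c-projective equivalence which is not affine produces a Killing vector field \cite[\S2.2]{BMMR}. A general Killing tensor produces no vector field, and there is no group acting on the manifold to which these methods could be applied.

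The third is the theory of obstructions to integrability. A closed negatively curved manifold has no non-trivial global Killing tensors, because its geodesic flow has a dense orbit; see \cite{DS} for conformal Killing tensors. By Kozlov \cite{Koz} and Kolokoltsov \cite{Kol}, the same holds for every metric on a closed surface of negative Euler characteristic. A related result on globally defined projectively equivalent metrics is in \cite{M03}. These results say nothing about local integrals, of which hyperbolic metrics have plenty. Kruglikov and Matveev \cite{KM} proved that a \emph{generic} metric has no non-trivial local Killing tensors. For analytic metrics in the two classes above, we determine all the exceptions. We know of no earlier result of this type that covers Killing tensors of arbitrary valence.

\subsection{Main theorems}

\begin{thm}\label{thm:main}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$ and negative sectional curvature. If its universal cover admits a non-trivial Killing tensor, then $(M,g)$ is locally symmetric.
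\end{thm}

Thus $M$ is covered by a real, complex or quaternionic hyperbolic space, or by the Cayley hyperbolic plane. The converse is obvious. In dimension two a topological assumption is enough.

\begin{thm}\label{thm:surface}
Let $g$ be any Riemannian metric on a closed connected surface $M$ with $\chi(M)<0$. If the universal cover admits a non-trivial Killing tensor, then $g$ has constant curvature.
\end{thm}

\begin{cor}\label{cor:local}
Let $(M,g)$ be closed, connected and real-analytic. Assume that it has negative curvature or is a surface with $\chi(M)<0$.
\begin{enumerate}
\item If some non-empty connected open subset of $M$ carries a non-trivial Killing tensor, then $g$ is locally symmetric.
\item If some such subset carries a non-affine projective vector field, or a metric which is projectively but not affinely equivalent to $g$, then $g$ has constant curvature.
\end{enumerate}
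\end{cor}

\begin{remark}
Einstein metrics are analytic. Hence the negatively curved Einstein manifolds of Fine and Premoselli \cite{FP} have no non-trivial Killing tensor on any connected open set.
\end{remark}

\begin{remark}
Complete surfaces of revolution show that closedness is needed. Ellipsoids and Liouville tori show that some assumption on curvature or topology is needed. Corollary \ref{cor:local} fails for smooth metrics, as one sees by perturbing a hyperbolic metric in a small ball. We do not treat non-positive curvature or indefinite signature.
\end{remark}

\subsection{Main idea of the proof}

The polynomial integrals on the universal cover form a Poisson algebra $\cP$. It is filtered by finite-dimensional representations of $\Gamma=\pi_1(M)$. Our aim is to find an integral of degree one in it.

First, the minimality of the action of $\Gamma$ on the sphere at infinity implies that a non-zero $\Gamma$-invariant space of integrals has no common zero. From this we deduce that $\cP$ has no proper non-zero invariant ideal.

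Second, we show that one non-constant integral yields $2n-2$ independent ones, which is the largest possible number. If the symplectic form were degenerate on the span of the Hamiltonian vector fields, the cross ratio at infinity would vanish on a family of quadruples on which it has to blow up. An integration by parts then shows that this span is everything.

Third, the Lie algebra of the Zariski closure of $\Gamma$ acts on $\cP$ by derivations which preserve the degree. Their commutators are Hamiltonian, with Hamiltonians in $\cP$. A dimension count shows that such a Hamiltonian has degree at most one, and Eberlein's theorem applies.

Several ideas come from elsewhere. Zariski closures of monodromy groups were used to produce symmetries by Gromov \cite{Gr} and by Benoist, Foulon and Labourie \cite{BFL}. The link between the cross ratio and the symplectic form is due to Otal \cite{Ot}. The integration by parts is familiar from the study of invariant two-forms, see Hamenst\"adt \cite{Ham}. For surfaces we use Kolokoltsov's holomorphic tensor \cite{Kol}.

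\subsection{Outline}

In \S2 we fix notation and list the known facts that we use. The three steps above occupy \S3, \S4 and \S5. Curvature plays no role in \S5. The main theorems are deduced in \S6.

\section{Preliminaries}

\subsection{The algebra of polynomial integrals}\label{sec:algebra}

Let $M$ be closed, with universal cover $\tM$ and deck group $\Gamma$. We identify vectors and covectors by means of $g$. Let $S$ be the unit tangent bundle of $\tM$, with geodesic flow $\varphi_t$, contact form $\alpha$, two-form $\omega=d\alpha$ and flip $\iota(v)=-v$. For a flow-invariant function $f$ let $X_f$ be the section of $\ker\alpha$ with $\omega(X_f,\cdot)=-df$, and put $\{f,h\}=X_fh$.

Let $\cK_l$ be the space of Killing tensors of valence $l$ on $\tM$. Let $\cP_l$ be the span of the restrictions to $S$ of $\cK_0,\dots,\cK_l$, and $\cP=\bigcup_l\cP_l$. Since $Q=1$ on $S$, we have $\cP_l\cong\cK_l\oplus\cK_{l-1}$, and the summands are the eigenspaces of $\iota$. The bracket on $\cP$ is the restriction of the canonical Poisson bracket, which maps $\cK_k\times\cK_l$ to $\cK_{k+l-1}$. A non-trivial Killing tensor exists if and only if $\cP\neq\R$.

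We use two known facts.
\begin{itemize}
\item[(K1)] Killing tensors of valence $l$ correspond to the parallel sections of a linear connection, which is analytic if $g$ is. In particular, a Killing tensor vanishing on an open set is zero. Moreover $\dim\cK_l=O(l^{2n-2})$. See \cite{Th,BCEG}.
\item[(K2)] Write $F\in\cK_l$ as $F=F^\circ+QR$ with $F^\circ$ trace-free. Then $F^\circ$ is a conformal Killing tensor, and $F^\circ=0$ exactly when $F\in Q\,\cK_{l-2}$. If $n\geq3$, a non-zero $F^\circ$ vanishes at each point to order at most $6l$ \cite{DS,BCEG}. If $n=2$ and $z$ is an isothermal coordinate, then $F^\circ=2\operatorname{Re}(a_F\,p_z^l)$, where $a_F\,\partial_z^l$ is a holomorphic $l$-vector field \cite{Kol}.
\end{itemize}
By (K1), a non-zero element of $\cP\otimes\C$ is non-zero on a dense open subset of $S$. So $\cP\otimes\C$ is an integral domain. By the bound on the dimensions, any $2n-1$ elements of $\cP$ are algebraically dependent.

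By a \emph{module} we mean a finite-dimensional $\Gamma$-invariant subspace $V\subset\cP$. Evaluation gives a flow-invariant, $\Gamma$-equivariant map
\[
\Phi=\Phi_V:S\to V^*,\qquad \Phi(x)(f)=f(x),
\]
whose image spans $V^*$. Let $Y_V\subset V^*\otimes\C$ be the Zariski closure of this image. It is irreducible, because $\C[Y_V]$ is the subalgebra of $\cP\otimes\C$ generated by $V$. Let $H_V\subset GL(V^*\otimes\C)$ be the Zariski closure of the image of $\Gamma$, and $H_V^0$ its identity component. These groups preserve $Y_V$.

\subsection{The space of geodesics in negative curvature}\label{sec:geodesics}

Assume that $M$ has negative curvature, and let $\partial\tM$ be the sphere at infinity. The following facts are standard \cite{Ba,KH,Ot}.

The orbit space $\c G=S/\varphi$ is a manifold of dimension $2n-2$ with symplectic form $\omega$. It is homeomorphic to the set of pairs $(\eta,\xi)$ of distinct points of $\partial\tM$, the backward and the forward endpoint. We regard the elements of $\cP$ as functions on $\cG$, and $X_f$ as the Hamiltonian vector field of $f$.

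We have $T\cG\cong\ker\alpha=E^s\oplus E^u$, and this splitting is continuous. The sets $W^s(\xi)=\{(\cdot,\xi)\}$ and $W^u(\eta)=\{(\eta,\cdot)\}$ are properly embedded smooth Lagrangian submanifolds, tangent to $E^s$ and $E^u$. Their lifts to $S$ tangent to $\ker\alpha$ are the strong stable and strong unstable manifolds. These are contracted exponentially by the forward and the backward flow, respectively.

The action of $\Gamma$ on $\partial\tM$ is minimal. Every $\gamma\neq1$ has an axis, which is a fixed point in $\cG$, and acts on $\partial\tM$ with north--south dynamics. The axes are dense in $\cG$. Each subgroup of finite index in $\Gamma$ has a dense orbit in $\cG$.

Finally, let $B_\xi$ be the Busemann functions, normalised at a base point. The Gromov product is defined by
\begin{equation}\label{eq:gromov}
-2(\eta|\xi)=B_\eta(p)+B_\xi(p),
\end{equation}
where $p$ is any point on the geodesic $(\eta,\xi)$. It is continuous on $\cG$, and it tends to $+\infty$ as $(\eta,\xi)$ approaches the diagonal.

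\section{Invariant spaces of integrals}\label{sec:modules}

In this section and the next, $M$ has negative curvature. Let $V$ be a module. Choose norms $\|\cdot\|_x$ on $V^*$ which depend continuously and $\Gamma$-equivariantly on $x\in S$. We denote the dual norms on $V$ in the same way. Define
\[
\Sigma^s(\xi)=\operatorname{span}\{\Phi(y)-\Phi(y'):y,y'\in W^s(\xi)\},\qquad
\widehat\Sigma^s(\xi)=\operatorname{span}\,\Phi(W^s(\xi)),
\]
and define $\Sigma^u(\eta)$ in the same way from $W^u(\eta)$.

\begin{lem}\label{lem:contraction}
The spaces $\Sigma^s$, $\widehat\Sigma^s$ and $\Sigma^u$ have constant dimensions and vary continuously. There are $C,c>0$ such that for all $x\in S$ with endpoints $(\eta,\xi)$ and all $t\geq0$,
\begin{equation}\label{eq:contraction}
\|w\|_{\varphi_tx}\le Ce^{-ct}\|w\|_x\quad(w\in\Sigma^s(\xi)),\qquad
\|w\|_{\varphi_{-t}x}\le Ce^{-ct}\|w\|_x\quad(w\in\Sigma^u(\eta)).
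\end{equation}
In particular $\Sigma^s(\xi)\cap\Sigma^u(\eta)=0$.
\end{lem}

\begin{proof}
The dimensions are lower semicontinuous and $\Gamma$-invariant functions on $\partial\tM$. By minimality they are constant. Hence the spaces locally have continuous bases. In particular, locally in $x$, the space $\Sigma^s(\xi)$ has a basis of vectors $\Phi(y_i)-\Phi(x)$, where $y_i$ lies on the strong stable manifold of $x$ and depends continuously on $x$. By flow invariance and the compactness of $M$,
\[
\|\Phi(y_i)-\Phi(x)\|_{\varphi_tx}=\|\Phi(\varphi_ty_i)-\Phi(\varphi_tx)\|_{\varphi_tx}\le C'\operatorname{dist}(\varphi_ty_i,\varphi_tx)\le C''e^{-ct}.
\]
Covering a compact fundamental domain by finitely many such neighbourhoods gives the first estimate. The second is proved in the same way. A vector in both spaces satisfies $\|w\|_x\le C^2e^{-2ct}\|w\|_x$ for all $t\ge0$, so it is zero.
\end{proof}

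\begin{prop}\label{prop:nozero}
The elements of a non-zero module have no common zero.
\end{prop}

\begin{proof}
Suppose that $\Phi(\eta_0,\xi_0)=0$. Then $\widehat\Sigma^s(\xi_0)=\Sigma^s(\xi_0)$. Since the dimensions are constant, $\widehat\Sigma^s=\Sigma^s$ everywhere. By \eqref{eq:contraction}, the function $x\mapsto\|\Phi(x)\|_x$ on $S/\Gamma$ tends to zero along every forward orbit. It therefore vanishes on the periodic orbits, which are dense. Hence $V=0$.
\end{proof}

\begin{prop}\label{prop:simple}
For every module $V$, the group $H_V^0$ acts transitively on $Y_V$. Consequently, every non-zero $\Gamma$-invariant ideal of $\cP$ contains $1$.
\end{prop}

\begin{proof}
We omit the index $V$. Let $Y'\subsetneq Y$ be Zariski closed and $H$-invariant, and take a non-zero element of $\C[Y]$ vanishing on $Y'$. The real and imaginary parts of its $\Gamma$-translates span a non-zero module, which vanishes on $\Phi^{-1}(Y')$. By Proposition \ref{prop:nozero}, $\Phi^{-1}(Y')$ is empty. So every point of $\Phi(S)$ has a dense $H$-orbit. Thus $\Phi(S)$ lies in one open orbit $\Omega$. As $Y$ is irreducible, $\Omega$ is a single $H^0$-orbit. Let $L\subset H^0$ be the stabiliser of a point $y\in\Omega$.

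Every element of $\Gamma$ has a fixed point in $\cG$, hence in $\Omega$. So the elements of $H^0$ which are conjugate into $L$ are Zariski dense. Let $T_L$ be a maximal torus of $L^0$, let $T\supset T_L$ be a maximal torus of $H^0$, and put $\nu=|L/L^0|$. Write $\operatorname{ch}(h)$ for the characteristic polynomial of $h$. If $h$ is conjugate into $L$, then $\operatorname{ch}(h^\nu)\in\operatorname{ch}(T_L)$. By density, $\operatorname{ch}(h^\nu)$ lies in the closure of $\operatorname{ch}(T_L)$ for all $h\in T$. The map $h\mapsto\operatorname{ch}(h^\nu)$ has finite fibres on $T$, so $\dim T\le\dim T_L$. Hence $T$ fixes $y$.

Now we argue as in \cite[\S2.13]{St}. Take a Borel subgroup $B=B_uT$ of $H^0$, with $B_u$ unipotent. The set $By=B_uy$ is closed, being an orbit of a unipotent group in an affine variety \cite[4.10]{Bo}. Since $H^0/B$ is complete, $\Omega=H^0\cdot By$ is closed too. Therefore $\Omega=Y$.

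A non-zero invariant ideal $I$ contains a non-zero module $V$. Then $Y_V$ is a single orbit different from $\{0\}$, so $0\notin Y_V$. By the Nullstellensatz, $V$ generates the unit ideal of $\C[Y_V]$. Taking real parts gives $1\in I$.
\end{proof}

\section{One integral implies maximal superintegrability}\label{sec:rank}

The purpose of this section is to prove the following statement.

\begin{thm}\label{thm:rank}
Let $M$ be closed and negatively curved, and let $\cP\neq\R$. Then $\Phi_{\cP_k}$ is an immersion of $\cG$ for all large $k$.
\end{thm}

\subsection{The Hamiltonian distribution}

For $x\in\cG$ put $D_x=\{X_f(x):f\in\cP\}$. Let $q>0$ be the maximum of $\dim D_x$, and let $2r$ be the maximum of the rank of $\omega|_{D_x}$. Fix $V=\cP_k$ so large that both maxima are already attained with $f\in V$. The set
\[
U=\{x\in\cG:\operatorname{rank}d\Phi_x=q\}
\]
is open, non-empty and invariant under $\Gamma$ and $\iota$.

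Let $\Pi_x$ be the skew form $(f,h)\mapsto\{f,h\}(x)$ on $V$. The components of its $r$-th exterior power span a non-zero module. By Proposition \ref{prop:nozero}, \emph{$\Pi_x$ has rank $2r$ at every point of $\cG$}. Put $\fa_x=\ker\Pi_x$.

Let $V^s(\xi),V^u(\eta)\subset V$ be the annihilators of $\Sigma^s(\xi)$ and $\Sigma^u(\eta)$. Thus $V^s(\xi)$ consists of the functions that are constant on $W^s(\xi)$. For such $f$ the field $X_f$ is tangent to the Lagrangian submanifold $W^s(\xi)$. The same holds for $V^u(\eta)$ and $W^u(\eta)$. By Lemma \ref{lem:contraction},
\begin{equation}\label{eq:sum}
V=V^s(\xi)+V^u(\eta)\qquad\text{for all }x=(\eta,\xi)\in\cG.
\end{equation}
The elements of $V^0_x=V^s(\xi)\cap V^u(\eta)$ have zero differential at $x$, so $V^0_x\subset\fa_x$. The quotient $V^s(\xi)/V^0_x$ is dual to $\Sigma^u(\eta)$. By \eqref{eq:contraction}, its elements decay exponentially in the quotient norm along the forward orbit of $x$. Likewise, the elements of $V^u(\eta)/V^0_x$ decay along the backward orbit.

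\begin{lem}\label{lem:split}
For every $x=(\eta,\xi)\in\cG$ we have $\fa_x=(\fa_x\cap V^s(\xi))+(\fa_x\cap V^u(\eta))$.
\end{lem}

\begin{proof}
Let $x$ be the axis of $\gamma$. The eigenvalues of $\gamma$ on the two summands of $V/V^0_x$ lie on different sides of the unit circle. So the invariant subspace $\fa_x/V^0_x$ splits accordingly. All the spaces involved have constant dimension and vary continuously, and the dimension of an intersection is upper semicontinuous. The claim follows, since the axes are dense.
\end{proof}

On $U$, the null space $D^0_x=D_x\cap D_x^\perp=\{X_a(x):a\in\fa_x\}$ of $\omega|_{D_x}$ has dimension $q-2r$. By Lemma \ref{lem:split}, it is the direct sum of $D^0\cap E^s$ and $D^0\cap E^u$. The dimensions of the summands are upper semicontinuous and have constant sum, so they are locally constant. They are constant because $\Gamma$ has a dense orbit. The flip exchanges the summands, so
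\begin{equation}\label{eq:half}
\dim(D^0\cap E^s)=\dim(D^0\cap E^u)=\tfrac12(q-2r)\quad\text{on }U.
\end{equation}

\subsection{The distribution is symplectic}

Choose an axis $x_0=(\eta_0,\xi_0)\in U$. Let $N$ be the component through $x_0$ of $\{x\in U:\Phi(x)=\Phi(x_0)\}$. It is a closed submanifold of $U$, and $TN=D^\perp$.

By the maximality of $q$, every $f\in\cP$ is locally on $U$ a smooth function of $q$ independent elements of $V$. Hence $f$ is constant on $N$, and
\[
\fk=\{f\in\cP:df(y)=0\}
\]
does not depend on $y\in N$. The map $V\to\cP/\fk$ is onto, and $\dim\cP/\fk=q$. Also $\fa=\fa_y$ is the same for all $y$ in the closure of $N$ in $\cG$.

Put $Z=\fa/(\fa\cap\fk)$. Each $z\in Z$ defines a vector field $X_z$ on $N$, and $z\mapsto X_z(y)$ is an isomorphism $Z\to D^0_y$. We write $\exp(z)$ for the time-one map of $X_z$ on $N$, wherever it is defined. Let $Z^s(\xi)$ and $Z^u(\eta)$ be the images in $Z$ of $\fa\cap V^s(\xi)$ and $\fa\cap V^u(\eta)$. For $y=(\eta,\xi)\in N$ they correspond to $D^0_y\cap E^s$ and $D^0_y\cap E^u$. So they depend continuously on $y\in N$.

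\begin{lem}\label{lem:flows}
The fields $X_z$ commute. If $y=(\eta,\xi)\in N$ and $z\in Z^s(\xi)$, then $\exp(z)y$ is defined and lies in $N\cap W^s(\xi)$. The same holds for $Z^u(\eta)$ and $W^u(\eta)$.
\end{lem}

\begin{proof}
Let $a,b\in\fa$. Extend $a$ to a local section $a(x)\in\fa_x$ with $a(y)=a$. Differentiating $\Pi_x(a(x),b)=0$ at $y$ gives $d\{a,b\}(y)=0$. Hence $[X_a,X_b](y)=0$.

Now represent $z\in Z^s(\xi)$ by $a\in\fa\cap V^s(\xi)$. We may change $a$ by an element of $V^0_y\subset\fa\cap\fk$. The class of $a$ modulo $V^0_y$ decays along the forward orbit. So we can arrange that $\|a\|_{x}$ is as small as we like, for some $x\in S$ over $y$. On the unit ball around $x$ we have $|X_a|\le C\|a\|_x$, with $C$ independent of $x$. Thus the flow $\psi_s$ of $X_a$ on $\cG$ is defined at $y$ for $0\le s\le1$. The curve $\psi_s(y)$ lies in $W^s(\xi)$.

It remains to show that this curve does not leave $N$. Suppose that it lies in $N$ for $s<s_*\le1$. For $f\in\cP$ put $\theta_s(f)=(\psi_s^*df)(y)\in T^*_y\cG$. Then $\frac{d}{ds}\theta_s(f)=\theta_s(\{a,f\})$, and $\ker\theta_s=\fk$ for $s<s_*$. So $\{a,\cdot\}$ preserves $\fk$ and induces an endomorphism $A$ of $\cP/\fk$, and $\theta_s=\theta_0\,e^{sA}$. By continuity, $\theta_{s_*}$ has rank $q$ on $V$. Hence $\psi_{s_*}(y)\in U$, and so $\psi_{s_*}(y)\in N$. Since $X_a$ is tangent to $N$, this proves the claim.
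\end{proof}

\begin{prop}\label{prop:symplectic}
We have $q=2r$.
\end{prop}

\begin{proof}
Suppose that $q>2r$. By \eqref{eq:half} we can choose non-zero $a\in Z^s(\xi_0)$ and $b\in Z^u(\eta_0)$. Define two paths in $\partial\tM$ by
\[
\exp(sa)x_0=(\eta_s,\xi_0)\quad(s\geq0),\qquad \exp(tb)x_0=(\eta_0,\xi_t)\quad(0\le t\le1).
\]
We take $b$ so small that $\xi_1\neq\xi_0$.

\emph{Step 1: $\eta_s\to\xi_0$ as $s\to\infty$.} Let $\gamma\in\Gamma$ have attracting point $\eta_0$ and repelling point $\xi_0$. It preserves $N$, and it acts on $Z^s(\xi_0)\subset E^s_{x_0}$ with spectral radius less than one. The map $z\mapsto\exp(z)x_0$ from $Z^s(\xi_0)$ to $W^s(\xi_0)$ commutes with $\gamma$. It is injective on some ball $|z|\le\varepsilon$.

For large $s$, let $j(s)$ be the least $j\geq 0$ with $|\gamma^j(sa)|\le\varepsilon$. Then $j(s)\to\infty$, and $\gamma^{j(s)}(sa)$ stays in a compact annulus around $0$. So $\gamma^{j(s)}\eta_s$ stays in a compact subset of $\partial\tM\setminus\{\eta_0\}$. The claim follows from north--south dynamics.

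\emph{Step 2: closing the rectangle.} The condition
\begin{equation}\label{eq:direct}
Z=Z^u(\eta_s)\oplus Z^s(\xi_t)
\end{equation}
is open in $(s,t)$, and it holds for $s=0$. Let $s_0\in(0,\infty]$ be maximal such that it holds on $\mathcal R=[0,s_0)\times[0,1]$. On $\mathcal R$ there are unique continuous maps $u(s,t)\in Z^u(\eta_s)$ and $w(s,t)\in Z^s(\xi_t)$ with
\[
\zeta(s,t):=sa+u(s,t)=tb+w(s,t).
\]
By Lemma \ref{lem:flows}, we obtain continuous maps $\mathcal R\to N$,
\[
P(s,t)=\exp(u)\exp(sa)x_0\in W^u(\eta_s),\qquad P'(s,t)=\exp(w)\exp(tb)x_0\in W^s(\xi_t).
\]
Since the fields $X_z$ commute, near any $(s_1,t_1)\in\mathcal R$ we have
\[
P(s,t)=\exp\bigl(\zeta(s,t)-\zeta(s_1,t_1)\bigr)P(s_1,t_1),
\]
and the same formula holds for $P'$. So the set $\{P=P'\}$ is open as well as closed. It contains $(0,0)$. Hence $P=P'$, which means that $P(s,t)=(\eta_s,\xi_t)$ on $\mathcal R$.

\emph{Step 3: the cross ratio vanishes.} The map $P$ is continuous into the leaf $\mathcal L$ of $D^0$ through $x_0$. This leaf is isotropic. So $\ker\alpha$ is a flat connection on the restriction of the $\R$-bundle $S\to\cG$ to $\mathcal L$, and $P$ has a horizontal lift $\widetilde P:\mathcal R\to S$.

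For fixed $s$, the path $P(s,\cdot)$ factors through the smooth map $z\mapsto\exp(z)(\eta_s,\xi_0)$ from $Z^u(\eta_s)$ to $\mathcal L\cap W^u(\eta_s)$. Hence $\widetilde P(s,\cdot)$ lies in one strong unstable manifold. Likewise $\widetilde P(\cdot,t)$ lies in one strong stable manifold. If $p(s,t)$ denotes the foot point of $\widetilde P(s,t)$, then $B_{\eta_s}(p(s,t))$ depends only on $s$, and $B_{\xi_t}(p(s,t))$ depends only on $t$. By \eqref{eq:gromov},
\begin{equation}\label{eq:cross}
(\eta_s|\xi_t)-(\eta_s|\xi_0)=(\eta_0|\xi_t)-(\eta_0|\xi_0)\quad\text{on }\mathcal R.
\end{equation}

\emph{Step 4: the contradiction.} If $s_0=\infty$, take $t=1$. By Step 1, the left side of \eqref{eq:cross} tends to $-\infty$, which is impossible.

If $s_0<\infty$, then \eqref{eq:direct} fails at $(s_0,t)$ for some $t$. Suppose that $\eta_{s_0}\neq\xi_t$. Then $(\eta_{s_0},\xi_t)$ is a point of $\cG$ in the closure of $N$. Lemma \ref{lem:split} gives $Z=Z^u(\eta_{s_0})+Z^s(\xi_t)$. Both spaces have dimension $\frac12\dim Z$, because $(\eta_{s_0},\xi_0)$ and $(\eta_0,\xi_t)$ lie in $N$. So \eqref{eq:direct} holds after all. Therefore $\eta_{s_0}=\xi_t$, while $\eta_{s_0}\neq\xi_0$. Now the left side of \eqref{eq:cross} tends to $+\infty$ as $s\to s_0$, which is again impossible.
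\end{proof}

\subsection{Proof of Theorem \ref{thm:rank}}

The form $\Pi_x$ has rank $2r=q$ everywhere. So $U=\cG$, and $D$ is a smooth symplectic subbundle of rank $2r>0$. Put $m=n-1$ and suppose that $r<m$. This is impossible for $n=2$.

Let $n=3$, so that $r=1$. By \eqref{eq:sum}, $D$ is the sum of the isotropic subspaces $D\cap E^s$ and $D\cap E^u$. So $D\cap E^s$ is a continuous line subbundle of $E^s$. The foot point projection identifies $E^s_v$ with $v^\perp$. We obtain a line field on a two-dimensional unit sphere, a contradiction.

Let $n\geq4$. The distribution $D$ is integrable because $\cP$ is closed under the bracket, and $D^\perp=\ker d\Phi$ is integrable too. Write $\omega=\omega_1+\omega_2$ according to $T\cG=D\oplus D^\perp$. In local product coordinates these forms have bidegrees $(2,0)$ and $(0,2)$, so $d\omega=0$ implies $d\omega_1=0$.

We regard $\omega_1$ as a form on the closed manifold $S/\Gamma$. It satisfies $\iota^*\omega_1=-\omega_1$. The fibres $S^{n-1}$ are $2$-connected, so every class in $H^2(S/\Gamma;\R)$ comes from $M$ and is fixed by $\iota$. Hence $\omega_1=d\beta$ for a one-form $\beta$.

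Pointwise we have $\omega_1^j\wedge\omega^{m-j}=\kappa_j\omega^m$, where $\kappa_j=\binom rj/\binom mj$. Stokes' theorem for $\alpha\wedge\beta\wedge\omega_1^{j-1}\wedge\omega^{m-j}$ gives
\[
\kappa_j\int_{S/\Gamma}\alpha\wedge\omega^m=\kappa_{j-1}\int_{S/\Gamma}\beta\wedge\omega^m,\qquad 1\le j\le m.
\]
The case $j=1$ shows that the integral on the right is non-zero. The case $j=r+1$ shows that it is zero. Thus $r=m$, and the theorem is proved. \qed

\section{From superintegrability to Killing vector fields}\label{sec:derivations}

In this section we make no assumption on the curvature. We assume instead that there are $f_1,\dots,f_{2n-2}\in\cP_k$ with
\begin{equation}\label{eq:Delta}
\Delta=\det(\{f_i,f_j\})\neq0\quad\text{in }\cP.
\end{equation}
On the dense open set $\{\Delta\neq0\}$, the $df_i$ form a basis of $(\ker\alpha)^*$. In particular the $f_i$ are algebraically independent, so
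\begin{equation}\label{eq:growth}
\dim\cP_l\geq c\,l^{2n-2}\quad\text{for some }c>0.
\end{equation}

\subsection{Derivations coming from the monodromy}

Let $\fh_l$ be the real Lie algebra of the Zariski closure of $\Gamma$ in $GL(\cP_l)$, and put $\fh=\fh_k$. For $l\geq k$ the restriction $\fh_l\to\fh$ is onto. For $\delta\in\fh$, let $\hat\delta$ be the section of $\ker\alpha$ over $\{\Delta\neq0\}$ with $\hat\delta f_i=\delta f_i$ for all $i$. It is flow-invariant, so it defines vector fields on the local orbit spaces of the geodesic flow. Put
\[
\mu_{\delta,\delta'}=\omega(\hat\delta,\hat\delta').
\]
Up to sign, this is the inverse of the matrix $(\{f_i,f_j\})$ evaluated on the vectors $(\delta f_i)$ and $(\delta'f_j)$. Hence $\Delta\,\mu_{\delta,\delta'}\in\cP$, and we view $\mu_{\delta,\delta'}$ as an element of the fraction field of $\cP$.

\begin{lem}\label{lem:derivation}
The span of the functions $\mu_{\delta,\delta'}$ is $\Gamma$-invariant. The operator $\{\mu_{\delta,\delta'},\cdot\}$ preserves $\cP_l$ for every $l\geq k$, and on $\cP_k$ it equals $\pm[\delta,\delta']$.
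\end{lem}

\begin{proof}
Let $\delta_l\in\fh_l$ be a lift of $\delta$, and let $f\in\cP_l$. By \S\ref{sec:algebra} there is a polynomial relation $R(f,f_1,\dots,f_{2n-2})=0$. Choose one of least degree in the first variable. Then $\partial_0R(f,f_1,\dots,f_{2n-2})$ is a non-zero element of $\cP$.

The ideal of relations among the elements of $\cP_l$ is invariant under $\Gamma$, hence under $\fh_l$. Therefore
\[
\partial_0R\cdot\delta_lf+\textstyle\sum_i\partial_iR\cdot\delta f_i=0.
\]
Differentiating the relation along $\hat\delta$ gives the same equation with $\hat\delta f$ in place of $\delta_lf$. So $\hat\delta f=\delta_lf$. In particular, $\hat\delta$ preserves $\cP_l$ and does not depend on the choice of the $f_i$. Thus $\delta\mapsto\hat\delta$ is $\Gamma$-equivariant, which proves the first claim.

The bracket $\cP_k\times\cP_k\to\cP_{2k}$ is equivariant under $\Gamma$, hence under $\fh_{2k}$. This gives $\hat\delta\{f_i,f_j\}=\{\hat\delta f_i,f_j\}+\{f_i,\hat\delta f_j\}$, so $\hat\delta$ is a symplectic vector field. The commutator of two symplectic vector fields $\hat\delta,\hat\delta'$ is Hamiltonian, with Hamiltonian $\pm\omega(\hat\delta,\hat\delta')$. This proves the remaining claims.
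\end{proof}

\subsection{Hamiltonians which preserve the degree}

\begin{lem}\label{lem:count}
Assume \eqref{eq:Delta}. Let $O\subset\tM$ be open and connected, and let $\mu$ be a finite sum of Killing tensors on $O$, restricted to unit vectors. Suppose that $\{\mu,\cP_l\}\subset\cP_l|_O$ for all $l\geq k$. Then $\mu$ is the sum of a constant and a Killing vector field.
\end{lem}

\begin{proof}
Write $\mu=\mu_e+\mu_{e-1}$, with Killing tensors of valence $e$ and $e-1$, and with $e$ minimal. Suppose that $e\geq2$. By minimality, $\mu_e$ is not divisible by $Q$. So there is $p\in O$ such that the polynomial $\sigma=\mu_e|_{T_p\tM}$ is not divisible by $Q_p$. Take coordinates $x$ centred at $p$, with momenta $v$, such that $Q_p=\sum v_i^2$. Let $\mathcal N=\{v\in\C^n:Q_p(v)=0\}$.

Let $F\in\cK_l$ with $l\geq k$. The space $\cP_l$ is invariant under the flip, so $\{\mu_e,F\}$ restricts to an element of $\cP_l|_O$. It is homogeneous of degree $l+e-1>l$, and is therefore divisible by $Q$. Since $Q$ commutes with $F$ and $\mu_e$, it follows that
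\begin{equation}\label{eq:modQ}
\{Q,F^\circ\}\equiv0,\qquad\{\mu_e,F^\circ\}\equiv0\pmod Q.
\end{equation}

Suppose that $F^\circ\neq0$. By (K2) it has a finite vanishing order $j$ at $p$. Let $G(x,v)$ be its Taylor term of degree $j$ in $x$. This term is harmonic of degree $l$ in $v$. The lowest Taylor term of a multiple of $Q$ is a multiple of $Q_p$. So the terms of degree $j-1$ in \eqref{eq:modQ} give
\begin{equation}\label{eq:translations}
\sum_iv_i\frac{\partial G}{\partial x_i}=0,\qquad\sum_i\frac{\partial\sigma}{\partial v_i}\frac{\partial G}{\partial x_i}=0\qquad\text{for }v\in\mathcal N.
\end{equation}

We have $\sigma\neq0$ on a dense subset of $\mathcal N$. Indeed, $\mathcal N$ is irreducible for $n\geq3$, and for $n=2$ it consists of two conjugate lines while $\sigma$ is real. Where $\sigma(v)\neq0$, the vectors $v$ and $\nabla\sigma(v)$ are independent, since $v\cdot v=0$ and $v\cdot\nabla\sigma(v)=e\,\sigma(v)$. Fix a subspace $\Lambda\subset\C^n$ of dimension $n-2$ which is complementary to their span for a dense set of $v\in\mathcal N$. A harmonic polynomial is determined by its values on $\mathcal N$. So, by \eqref{eq:translations}, $G$ is determined by its restriction to $\Lambda\times\mathcal N$.

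For $n=2$ this forces $j=0$. For $n\geq3$ we have $j\le6l$ by (K2). The polynomials of degree at most $6l$ on $\Lambda$ form a space of dimension $O(l^{n-2})$, and so do the harmonic polynomials of degree $l$. Filtering the space of all $F^\circ$ by the vanishing order at $p$, we obtain
\[
\dim\cK_l-\dim\cK_{l-2}=O(l^{2n-4}).
\]
Hence $\dim\cP_l=O(l^{2n-3})$, which contradicts \eqref{eq:growth}.
\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{thm:main}}

By Theorem \ref{thm:rank}, condition \eqref{eq:Delta} holds for some $k$. Put $V=\cP_k$. We first show that $\fh$ is not abelian. Otherwise $H^0_V$ is abelian. It is transitive on $Y_V$ by Proposition \ref{prop:simple}, so an element with a fixed point in $Y_V$ fixes all of $Y_V$. Since $Y_V$ spans $V^*\otimes\C$, such an element is the identity. Every element of $\Gamma$ has a fixed point. So a subgroup of finite index acts trivially on $V$. This subgroup has a dense orbit in $\cG$, hence $V=\R$, contradicting \eqref{eq:Delta}.

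Next consider
\[
I=\{h\in\cP:\ h\,\mu_{\delta,\delta'}\in\cP\text{ for all }\delta,\delta'\in\fh\}.
\]
This ideal contains $\Delta$, and it is $\Gamma$-invariant by Lemma \ref{lem:derivation}. By Proposition \ref{prop:simple} it contains $1$. Thus all $\mu_{\delta,\delta'}$ lie in $\cP$.

Choose $\delta,\delta'$ with $[\delta,\delta']\neq0$. By Lemma \ref{lem:derivation}, $\mu=\mu_{\delta,\delta'}$ is not constant, and it satisfies the assumptions of Lemma \ref{lem:count} with $O=\tM$. So $\tM$ has a non-zero Killing vector field. As $\tM$ is complete, its isometry group is not discrete. By Eberlein's theorem, stated in \S1.1, $M$ is locally symmetric. \qed

\subsection{Proof of Theorem \ref{thm:surface}}

The results of \S\S\ref{sec:modules}--\ref{sec:rank} are not available here, and we use the holomorphic tensors of (K2) instead. We may assume that $M$ is oriented. Since $\cP\neq\R$, there is $l\geq1$ for which the complex span $\mathcal B$ of the $l$-vector fields $a_F\,\partial_z^l$, $F\in\cK_l$, is non-zero.

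\emph{No subgroup of finite index in $\Gamma$ preserves a line in $\mathcal B$.} Indeed, such a line would give a non-zero holomorphic section of $T^{\otimes l}\otimes E$ on a finite cover of $M$. Here $T$ is the holomorphic tangent bundle and $E$ is a flat line bundle. This is impossible, because the degree of $T^{\otimes l}\otimes E$ is negative.

This has two consequences. First, there are $f_1,f_2\in\cK_l$ such that $a_{f_1}$ and $a_{f_2}$ are linearly independent over $\C$. The coefficient of $p_z^{2l-1}$ in $\{f_1,f_2\}$ is $\pm l\,(a_{f_1}a_{f_2}'-a_{f_2}a_{f_1}')\neq0$. So \eqref{eq:Delta} holds. We take $k=2l$ and $V=\cP_k$, so that $\{f_1,f_2\}\in V$. By \S\ref{sec:algebra}, $Y=Y_V$ is an irreducible affine surface.

Second, $\mathcal B$ is a subquotient of $V\otimes\C$, so $H^0_V$ is not solvable, by the Lie--Kolchin theorem. Let $\mathfrak s\neq0$ be a semisimple subalgebra of $\fh$, and let $G_1\subset H_V$ be the corresponding connected complex group. It acts non-trivially on $Y$, because $Y$ spans $V^*\otimes\C$.

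A one-dimensional homogeneous space of $G_1$ is a projective line, which does not embed in an affine variety. So $G_1$ has an open orbit in $Y$, and all its other orbits are fixed points. Invariant regular functions are constant and separate closed orbits, so there is at most one fixed point.

The functions
\[
\mu_{\delta,\delta'}=\pm\frac{\delta f_1\cdot\delta'f_2-\delta f_2\cdot\delta'f_1}{\{f_1,f_2\}},\qquad\delta,\delta'\in\fh,
\]
are rational on $Y$. The set where some of them fails to be regular is a proper closed subset. It is invariant under $\Gamma$ by Lemma \ref{lem:derivation}, hence under $H_V$. So it misses the open orbit and has at most one point. Therefore each $\mu=\mu_{\delta,\delta'}$ is regular on the normalisation of $Y$. In other words, it is integral over $\C[Y]\subset\cP\otimes\C$.

Let $O\subset\tM$ be the dense open set of points $p$ such that $\{f_1,f_2\}$ does not vanish identically on the circle $S_p$. For $p\in O$, the restriction $\mu|_{S_p}$ is a rational function of $e^{i\vartheta}$, where $\vartheta$ is the angle on $S_p$. It is integral over $\C[e^{i\vartheta},e^{-i\vartheta}]$, so it is a trigonometric polynomial. Its degree is at most $2k$, the degree of the numerator. Its coefficients are smooth in $p$, because multiplication by $\{f_1,f_2\}|_{S_p}$ is an injective linear map depending smoothly on $p$. Since $\mu$ is flow-invariant, it is a sum of Killing tensors on $O$.

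By Lemmas \ref{lem:derivation} and \ref{lem:count}, on each component of $O$ the function $\mu_{\delta,\delta'}$ is the sum of a constant and a Killing vector field, and this field acts on $V$ as $\pm[\delta,\delta']$. These commutators span a space containing $\mathfrak s$, and $\dim\mathfrak s\geq3$. So each component of $O$ carries three linearly independent Killing vector fields, and has constant curvature. As $O$ is dense, the curvature of $g$ is constant. \qed

\subsection{Proof of Corollary \ref{cor:local}}

A local parallel section of an analytic connection continues along every path. By (K1), a local Killing tensor of an analytic metric therefore extends to $\tM$. So (1) follows from Theorems \ref{thm:main} and \ref{thm:surface}.

For (2), note that the local flow of a non-affine projective vector field produces a metric $\hat g$ which is projectively but not affinely equivalent to $g$. For any such $\hat g$, the tensor
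\[
\left|\frac{\det g}{\det\hat g}\right|^{2/(n+1)}\hat g
\]
is a Killing tensor of $g$, see \cite{MT}. If it were trivial, we would have $\hat g=\lambda g$ with $|\lambda|^{(1-n)/(n+1)}$ constant. Then $\lambda$ would be constant, and the metrics would be affinely equivalent. Hence $g$ is locally symmetric by (1). For $n=2$ this means constant curvature. For $n\geq3$ we apply Sinjukov's theorem \cite{Sin}: a locally symmetric metric which is projectively but not affinely equivalent to another metric has constant curvature. \qed

\end{document}
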